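# Exponential decay of semiclassical semigroups with partially hyperbolic undamped sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semigroups generated by semiclassical pseudodifferential operators whose symbols have a non-positive real part. We prove a decay estimate, valid for all times, whenever the set of undamped trajectories is partially hyperbolic. The rate involves the strong unstable Lyapunov exponents, the entropies along the strong stable and unstable leaves, and the quadratic approximations of the symbol. No regularity of the undamped set is needed, and the entropy of the central direction does not enter. The estimate contains both gaps of Nonnenmacher and Zworski, for hyperbolic and for normally hyperbolic trapping, and gives resonance-free strips for open sets of systems of neither kind. With no dynamical assumption, it also yields the exact rate of decay that is uniform in the semiclassical parameter.

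**Key words.** Exponential decay, quadratic operators, partial hyperbolicity, topological pressure, resonances.

**AMS Subject Classification.** 47D06, 35B34, 35S05, 37D30.

## 1. Some facts about dissipative semiclassical operators

Our operators act on $L^2(\mathbb R^n)$ and are given in the Weyl quantization by
$$P=p^w(x,hD_x)-h\,c^w(x,hD_x),\qquad 0<h\le 1,$$
where $p,c$ are complex-valued and bounded on $\mathbb R^{2n}$ with all their derivatives. We write $X=(x,\xi)$ and $p=-a-ib$ with $a,b$ real, and assume
$$a\ge0,\qquad \liminf_{|X|\to\infty}a(X)>0.$$
Let $U(t)=e^{tP/h}$ and let $\Phi_t$ be the Hamiltonian flow of $b$. The *undamped set*
$$K=\{X: a(\Phi_tX)=0\text{ for all }t\in\mathbb R\}$$
is compact and invariant, and we assume that it is not empty. The problem is to find how fast $\|U(t)\|$ decays in spite of the trajectories of $K$. Three mechanisms of decay are known.

The first is the uncertainty principle. Pravda-Starov [PS] proved that $\|e^{tq^w}\|$ decays exponentially when $q$ is an elliptic quadratic form with $\operatorname{Re}q\le0$ and $\operatorname{Re}q\not\equiv0$. This led to the theory of singular spaces [HP1, AB] and to the analysis of isolated doubly characteristic points [HHS, HP2].

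The second is dispersion on a hyperbolic set. Following Ikawa [Ik], Nonnenmacher and Zworski [NZ1] obtained a gap of width $-\mathcal P(-\frac12\log J^u)$, where $\mathcal P$ is the topological pressure and $J^u$ the unstable Jacobian. See [Sc] for damped waves.

The third is dispersion transversally to a smooth symplectic, normally hyperbolic manifold [WZ, NZ2, Dy]. The gap is then half the minimal transversal rate of volume expansion, whatever the flow on the manifold.

As pointed out in [NZ2, §1.1], when the last two results both apply, either one may be the better. Neither applies to a set which is fractal in some directions and non-hyperbolic in others. We shall combine the three mechanisms in one formula, whose terms we now define.

**Quadratic approximations.** For $X\in K$, the quadratic form $q_X=\frac12p''(X)$ has a non-positive real part. Its Hessian matrix is denoted $q_X''$. The *complex linearized flow* is the solution of
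$$\dot\Psi_t=-\Omega\, q''_{\Phi_tX}\Psi_t,\qquad \Psi_0=I,\qquad \Omega=\begin{pmatrix}0&-iI\\ iI&0\end{pmatrix}.\tag{1.1}$$
It equals $d\Phi_t(X)$ when $a''$ vanishes along the orbit. If $\mathrm M(G)$ is the product of the moduli of the eigenvalues of $G$ outside the unit disc, we set
$$m_t(X)=\mathrm M\big(\overline{\Psi_t}^{\,-1}\Psi_t\big)^{-1/4}.$$
By Lemma 3.1, this continuous function is the norm of the propagator of $\partial_tv=q^w_{\Phi_tX}v$. It is therefore submultiplicative along orbits. For an invariant probability measure $\mu$ on $K$, we may define
$$\gamma(\mu)=\lim_{t\to\infty}-\frac1t\int\log m_t\,d\mu=\sup_{t>0}\,-\frac1t\int\log m_t\,d\mu\ \ge0 .$$
The *singular space* at $X$ is
$$S(X)=\{Z\in\mathbb R^{2n}:\operatorname{Re}q_{\Phi_tX}(d\Phi_t(X)Z)=0\text{ for all }t\in\mathbb R\}.$$

**Splittings.** A continuous $d\Phi_t$-invariant splitting $\mathbb R^{2n}=E^u_X\oplus E^c_X\oplus E^s_X$, $X\in K$, with $\dim E^u=\dim E^s=d\ge0$, is called *admissible* if:

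1. there are $C,\nu>0$ such that, for $t\ge0$ and unit vectors $v^*\in E^*_X$,
$$|d\Phi_tv^u|\ge C^{-1}e^{\nu t}\max(1,|d\Phi_tv^c|),\qquad |d\Phi_tv^s|\le Ce^{-\nu t}\min(1,|d\Phi_tv^c|);$$
2. $E^c$ is the symplectic orthogonal of $E^u\oplus E^s$;
3. $\operatorname{Re}q_X$ vanishes on $E^u_X\oplus E^s_X$.

If $E^c=\{0\}$, the terms containing $v^c$ are omitted. By (1), $E^u$ and $E^s$ are isotropic. Condition (3) is automatic if $a$ is the square of a smooth non-negative function. The trivial splitting, with $d=0$, is always admissible. We set
$$J^u_t(X)=|\det d\Phi_t|_{E^u_X}|,\qquad \lambda(\mu)=\int\log J_1^u\,d\mu .$$
Thus $\lambda(\mu)$ is the averaged sum of the Lyapunov exponents along $E^u$.

**Partial entropies.** Two points $X,X'\in K$ are *$\rho$-related* if $D_t=\Phi_{-t}X'-\Phi_{-t}X$ satisfies $|D_t|\le\rho$ for $t\ge0$ and
$$D_t\to0,\qquad \operatorname{dist}(D_t,E^u_{\Phi_{-t}X})=o(|D_t|)\qquad(t\to+\infty).$$
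This expresses that they lie on one local strong unstable leaf. A set is $(t,\delta)$-separated if any two of its points are at distance at least $\delta$ at some time in $[0,t]$. For a real $\phi\in C(K)$, let $\phi_t(X)=\int_0^t\phi(\Phi_sX)\,ds$ and
$$\mathcal P^u(\phi)=\lim_{\rho\to0}\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\sup_\Sigma\sum_{X\in\Sigma}e^{\phi_t(X)},$$
where $\Sigma\subset K$ runs over the $(t,\delta)$-separated sets of pairwise $\rho$-related points. The *unstable entropy* is
$$\mathcal H^u(\mu)=\inf_{\phi\in C(K)}\Big(\mathcal P^u(\phi)-\int\phi\,d\mu\Big).$$
Reversing time defines $\mathcal P^s$ and $\mathcal H^s$. Since $\int\phi\,d\mu\le\mathcal P^u(\phi)\le\mathcal P(\phi)<\infty$, these entropies are finite, non-negative and upper semicontinuous. They vanish when $d=0$.

These definitions are adapted from Hu, Wu and Zhu [HWZ]. For partially hyperbolic diffeomorphisms of closed manifolds, they identify the analogous Legendre transform with the partial entropy of Ledrappier and Young [LY]. We shall not need this identification.

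## 2. Semigroups of dissipative semiclassical operators

### 2.1. Statement of the main result

Given an admissible splitting, we set
$$\boxed{\ \beta=\min_\mu\Big\{\int\operatorname{Re}c\,d\mu+\gamma(\mu)+\frac12\big(\lambda(\mu)-\mathcal H^u(\mu)-\mathcal H^s(\mu)\big)\Big\}\ }\tag{2.1}$$
where $\mu$ runs over the invariant probability measures on $K$.

**Theorem 2.1.** *For every admissible splitting and every $\beta'<\beta$, there are $C,h_0>0$ such that*
$$\|e^{tP/h}\|_{\mathcal L(L^2)}\le C\,h^{-d/2}e^{-\beta't},\qquad t\ge0,\quad 0<h<h_0 .$$

For the trivial splitting there is no loss in $h$, and the rate is exact.

**Theorem 2.2.** *The supremum of the numbers $\beta'$ for which $\|e^{tP/h}\|\le Ce^{-\beta't}$ for all $t\ge0$, uniformly for small $h$, equals*
$$\beta_0=\min_\mu\Big\{\int\operatorname{Re}c\,d\mu+\gamma(\mu)\Big\}.$$
*If $c=0$, then $\beta_0>0$ if and only if there is no $X\in K$ for which $S(X)$ is coisotropic.*

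Theorem 2.1 also applies to scattering.

**Corollary 2.3.** *Let $V\in C_c^\infty(\mathbb R^n,\mathbb R)$ and let $I\subset(0,\infty)$ be a compact interval. Suppose that the union $K(I)$ of the bounded trajectories of $\xi^2+V(x)$ with energy in $I$ has a splitting satisfying (1) and (2). Let $I'$ be a compact subset of the interior of $I$, and let*
$$0<\beta'<\tfrac12\min_\mu\big(\lambda(\mu)-\mathcal H^u(\mu)-\mathcal H^s(\mu)\big).$$
*Then $-h^2\Delta+V$ has no resonance in $I'-ih[0,\beta']$ for small $h$.*

Finally, the condition $\beta>0$ is stable.

**Proposition 2.4.** *Suppose that $a''=0$ on $\{a=0\}$, and let $\beta'<\beta$. If $\tilde b$ is close enough to $b$ in the $C^2$ norm, the undamped set of $-a-i\tilde b$ is empty, or has an admissible splitting with the same $d$ and with $\tilde\beta>\beta'$.*

### 2.2. Some remarks about this result

*Hyperbolic sets.* Since $\mathcal P^u,\mathcal P^s\le\mathcal P$, we always have
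$$\beta\ge-\mathcal P\big(-\operatorname{Re}c-\tfrac12\log J_1^u\big).$$
When the flow is hyperbolic on each energy level, this is the rate of [NZ1, Sc]. If its unstable bundle has a dominating subbundle, we may take that subbundle as $E^u$ and obtain a second rate, to which the weak directions contribute no entropy.

*Normally hyperbolic sets.* If $K$ lies in a $C^1$ submanifold whose tangent space at the points of $K$ is $E^c$, then related points coincide. Hence $\mathcal H^u=\mathcal H^s=0$, and for $c=0$ we get $\beta\ge\frac12\min\lambda(\mu)$. This is the rate of [NZ2].

*Intermediate sets.* Suppose that $\mathcal P^u(-\delta_u\log J^u_1)\le0$ and $\mathcal P^s(-\delta_s\log J^u_1)\le0$. These are Bowen's dimension conditions for the slices of $K$ by the strong leaves. If $c=0$ and $\delta_u+\delta_s<1$, then
$$\beta\ge\tfrac12(1-\delta_u-\delta_s)\min_\mu\lambda(\mu).$$

*An open set of new examples.* Take $c=0$, $b=b_1(X_1)+b_2(X_2)$ and $a=a_1(X_1)^2+a_2(X_2)^2$ with $a_j\ge0$. Suppose that the undamped set of the first factor is hyperbolic, with $\mathcal P(-\frac12\log J^u_1)<0$, and that $\sup\|b_2''\|$ is smaller than its rate of expansion. Its stable and unstable bundles then give an admissible splitting for the product. Related points have the same coordinate $X_2$, because a difference in $X_2$ cannot decay as fast as a difference along $E^u$. So $\beta>0$, whatever the dynamics of $b_2$. By Proposition 2.4 this survives every small coupling of the two factors. In general, the undamped set is then neither hyperbolic nor a manifold.

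*The power of $h$.* Let $c=0$, let $\{a=0\}$ be a small ball around $0$, and let $b=x\cdot\xi$ near this ball. Then $d=n$ and $\beta=n/2$. A Gaussian of width $h^{1-\eta}$ keeps its norm up to the time $(1-2\eta)\log(1/h)$. The exponent $d/2$ in Theorem 2.1 is therefore optimal.

*Scope.* Theorem 2.2 is a counterpart of the theorem of [PS] for arbitrary symbols. When $a''=0$ on $K$, it reduces to a minimal average of the damping, as in Lebeau's formula [Le]. For $d\ge1$ we do not claim that $\beta$ is the exact spectral gap. The fractal uncertainty principle gives gaps on surfaces in cases where $\beta\le0$ [BD, DJN], and those results are not implied by ours. Unlike [NZ1, NZ2], we work only on $\mathbb R^n$.

### 2.3. Structure of the proof

We estimate $U(T)$ for one large time $T$, independent of $h$, in a space defined by a weight on phase space. On balls of radius $O(h^{1/2})$, the operator $U(T)$ is close to the propagator of a quadratic operator (§3.1, §3.2). This propagator is the tensor product of a dilation along $E^u$ and an operator in the central variables.

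The main step is the construction of two weights $w_u,w_s$ (§3.3). They are almost constant in the central direction and are test functions for Schur's lemma for the dilation. They are defined by optimizing over trees of pseudo-orbits, and the growth of these trees is bounded by $\mathcal P^u$ and $\mathcal P^s$. The central factor is estimated by its operator norm, which is why its entropy does not appear. We apply Schur's lemma in §3.4 and iterate in §3.5.

Weights varying on the scale $h^{1/2}$ go back to Sjöstrand [Sj]. Their use together with linearized models at a fixed time is found in [NZ2, FT]. We use the standard semiclassical calculus [Zw] freely.

## 3. Proof of Theorem 2.1

Throughout, $\varepsilon=h^{1/2}$, $\kappa=\Phi_T$ and $K_r=\{X:\operatorname{dist}(X,K)\le r\}$.

### 3.1. Quadratic propagators

Let $Q_t$, $0\le t\le T$, be polynomials of degree at most two on $\mathbb R^{2n}$, with integrable coefficients and $\operatorname{Re}Q_t\le0$. They are quantized with $h=1$. Let $q_t$ be the quadratic part of $Q_t$, and let $\Psi_t$ be the complex symplectic matrix associated with $q_t$ by (1.1). Differentiation gives
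$$\Psi_t^*\Omega\Psi_t=\Omega+\Xi_t,\qquad \Xi_t=-2\int_0^t\Psi_s^*\operatorname{Re}q_s''\,\Psi_s\,ds\ge0.\tag{3.1}$$
Suppose that the columns of a $2n\times n$ matrix $\mathsf C$ span a Lagrangian subspace on which $\Omega>0$. By (3.1), the same is true of $\Psi_t\mathsf C=\binom{A_t}{B_t}$. The Gaussian
$$g_t=(\det A_t)^{-1/2}e^{iB_tA_t^{-1}x\cdot x/2}$$
solves $\partial_tg_t=q_t^wg_t$, and
$$\|g_t\|^2=\pi^{n/2}\det\big(\tfrac12\mathsf C^*\Psi_t^*\Omega\Psi_t\mathsf C\big)^{-1/2}.\tag{3.2}$$

More generally, $\partial_tv=Q_t^wv$ preserves the products of polynomials and shifted Gaussians, the remaining coefficients being given by linear differential equations. Since $-\operatorname{Re}Q_t$ is a sum of squares of real affine functions, the norm of a solution in $\mathscr S$ does not increase. We obtain a contraction $\mathcal V[Q]:v(0)\mapsto v(T)$, which represents all solutions in $\mathscr S$ and is strongly continuous in the coefficients. For linear forms $\ell$,
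$$\mathcal V[q]\,\ell^w=(\ell\circ\Psi_T^{-1})^w\,\mathcal V[q].\tag{3.3}$$

**Lemma 3.1.** *Let $q_t$ be continuous in $t$, and let $G=\overline{\Psi_T}^{\,-1}\Psi_T$.*

*(i) $\|\mathcal V[q]\|=\mathrm M(G)^{-1/4}$.*

*(ii) Let $F_t$ be the real flow associated by (1.1) with $i\operatorname{Im}q_t$. Then $\|\mathcal V[q]\|=1$ if and only if $S=\{Z\in\mathbb R^{2n}:\operatorname{Re}q_t(F_tZ)=0,\ 0\le t\le T\}$ is coisotropic.*

*(iii) If $Q_t-q_t$ is real, then $\|\mathcal V[Q]\|\le\|\mathcal V[q]\|$.*

Formula (i) is due to Viola [Vi] for strictly positive autonomous flows, following Hörmander [Hö]. The rotation used for (iii) is borrowed from Lieb [Li].

*Proof.* (i) The operator $\mathcal G=\mathcal V[q]^*\mathcal V[q]$ is the propagator of the family $q_t$ followed by $\bar q_{T-t}$, whose flow is $G$. By (3.2) and the Cauchy–Binet formula,
$$\|\mathcal G^kg_0\|^2\ge C^{-1}\|\wedge^nG^k\|^{-1}.$$
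The spectral radius of $\wedge^nG$ is $\mathrm M(G)$, so $\|\mathcal G\|\ge \mathrm M(G)^{-1/2}$.

For the converse, we may replace $q_t$ by $q_t-\eta|Z|^2$ and let $\eta\to0$, because the norm is lower semicontinuous for strong convergence. Then $G^*\Omega G>\Omega$, so $G$ has no eigenvalue of modulus one. Its unstable and stable spaces $\Lambda_\pm$ are Lagrangian, and $\Omega>0$ on $\Lambda_+$. The Gaussian $g_+$ attached to $\Lambda_+$ is an eigenfunction of $\mathcal G$, with eigenvalue of modulus $\mathrm M(G)^{-1/2}$.

Consider the span of the functions $\ell_1^w\cdots\ell_k^wg_+$, where the $\ell_j$ vanish on $\Lambda_-$. By (3.3) it is invariant under $\mathcal G$, with eigenvalues of modulus at most $\mathrm M(G)^{-1/2}$. As $k$ varies, these spaces generate the dense space $\mathbb C[x]g_+$. Since $\mathcal G$ is selfadjoint, (i) follows.

(ii) We have $\overline{\Psi_T}^{\,-1}=\Omega\Psi_T^*\Omega$, so $G=I+\Omega\Xi_T$. The matrix $\Omega\Xi_T$ has the same eigenvalues as the Hermitian matrix $\Xi_T^{1/2}\Omega\Xi_T^{1/2}$. The eigenvalues of $G$ are thus real, and positive by continuity in $T$. As $\det G=1$, we have $\mathrm M(G)=1$ exactly when the form $\Omega$ vanishes on the range of $\Xi_T$.

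If $\operatorname{Re}q_t''$ annihilates one of the curves $\Psi_tZ$, $F_tZ$, then these curves coincide. Hence $\ker\Xi_T$ is the complexification of $S$. The condition therefore says that $S^\perp$ is isotropic, that is, that $S$ is coisotropic.

(iii) Let $Q^\theta(Z)=\theta^2Q(Z/\theta)$ for $\theta>0$, let $Q^0=q$, and put $f(\theta)=\|\mathcal V[Q^\theta]\|\le1$. The identity
$$Q^\theta(Z)+Q^\theta(Z')=Q^{\sqrt2\theta}\Big(\frac{Z+Z'}{\sqrt2}\Big)+q\Big(\frac{Z-Z'}{\sqrt2}\Big)$$
gives $f(\theta)^2=f(\sqrt2\theta)f(0)$. Hence $(f(1)/f(0))^{2^k}\le1/f(0)$ for all $k$, and $f(1)\le f(0)$. $\square$

### 3.2. Propagation of wave packets

This paragraph adapts standard wave packet estimates [CR, Ta]. For $X=(x,\xi)$, let
$$\mathcal T_Xv(y)=h^{-n/4}e^{i(y-x/2)\cdot\xi/h}\,v\big((y-x)/\varepsilon\big).$$
Write $X_t=\Phi_tX$. Up to a unimodular factor, $\mathcal T_{X_t}^*U(t)\mathcal T_X$ is the propagator $U_X(t)$ of the equation
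$$\partial_tv=\big(-\tilde a-i\tilde b-c(X_t+\varepsilon Z)\big)^wv,$$
where
$$\tilde a(Z)=h^{-1}a(X_t+\varepsilon Z),\qquad \tilde b(Z)=h^{-1}\big(b(X_t+\varepsilon Z)-b(X_t)-\varepsilon b'(X_t)Z\big).$$
Let $\alpha(t)=h^{-1}\int_0^ta(X_s)\,ds$. We denote by $\|v\|_k^2$ the sum of the $\|v_\omega\|^2$, where $v_\omega=Z_{i_1}^w\cdots Z_{i_l}^wv$ and $\omega=(i_1,\dots,i_l)$ has length $l\le k$.

**Lemma 3.2.** *Fix $T>0$.*

*(i) Uniformly in $X$, $h$ and $t\in[0,T]$,*
$$\|U_X(t)v\|_k^2\le C_{j,k}(1+\alpha(t))^{-j}\|v\|_{k+j}^2 .$$

*(ii) Let $h_k\to0$ and $X_k\to X\in K$. A subsequence of $U_{X_k}(T)$ converges strongly to*
$$\theta\, e^{-\int_0^Tc(\Phi_tX)dt}\,\mathcal V[Q],$$
*where $0\le\theta\le1$, $\operatorname{Re}Q_t\le0$, and $Q_t-q_{\Phi_tX}$ is real and affine. If $X_k=X$ for all $k$, then $\theta=1$ and $Q_t=q_{\Phi_tX}$.*

*Proof.* (i) Since $|\nabla a|^2\le Ca$, the sharp Gårding inequality and the composition formula give
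$$\tilde a^w\ge-C,\qquad \|(\partial_j\tilde a)^wu\|^2\le C(\tilde a^wu,u)+C'\|u\|^2 .$$
The derivatives of $\tilde a$ and $\tilde b$ of order at least two are uniformly bounded, and $\nabla\tilde b(0)=0$. Let $v$ be a solution and $f_k=\|v\|_k^2$. When we commute the equation with the operators $Z_i^w$, every commutator contributes $O(f_k)$ to $\dot f_k$, except for terms $(v_{\omega'},(\partial_j\tilde a)^wv_\omega)$. These are absorbed by the preceding inequality, and we get
$$\dot f_k\le Cf_k-\sum_\omega(\tilde a^wv_\omega,v_\omega).$$
Taylor's formula and $|\nabla\tilde a(0)|^2\le C\dot\alpha$ give $(\tilde a^wu,u)\ge\frac12\dot\alpha\|u\|^2-C\|u\|_1^2$. Thus
$$\dot f_k\le Cf_k\qquad\text{and}\qquad \dot f_k\le-\tfrac12\dot\alpha f_k+Cf_{k+1}.$$
The first inequality proves the case $j=0$. For $j\ge1$, take the convex combination with weight $2j/(2j+\alpha)$ on the second:
$$\frac d{dt}\big[(2j+\alpha)^jf_k\big]\le C(2j+\alpha)^jf_k+C(2j+\alpha)^{j-1}f_{k+1}.$$
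Induction on $j$ concludes.

(ii) If $\alpha_k(T)$ is unbounded, then (i) gives a subsequence with limit zero. Otherwise, the linear forms $\ell_k(t)=d\tilde a(0)$ are bounded in $L^2(0,T)$. After extraction, $\ell_k\rightharpoonup\ell$, and the measures $\dot\alpha_k\,dt$ converge weakly on $[0,T]$ to $\ell_0\,dt+\varsigma$ with $\varsigma$ singular. Passing to the limit in $\tilde a(Z)\ge0$ for rational $Z$ shows that
$$Q_t=q_{\Phi_tX}-\ell(t)-\ell_0(t)$$
has a non-positive real part for almost every $t$.

For $v\in\mathscr S$, the functions $e^{\alpha_k(t)}U_{X_k}(t)v$ are bounded in $\mathscr S$, with time derivatives bounded in $L^2(0,T;\mathscr S)$. They are therefore relatively compact in $C([0,T];\mathscr S)$. By Taylor's formula, any limit solves $\partial_tu=(q_{\Phi_tX}-\ell-c(\Phi_tX))^wu$, and is thus unique. This proves (ii) with $\theta=e^{-\varsigma([0,T])}$. If $X_k=X$, then $\alpha_k$ and $\ell_k$ vanish. $\square$

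Let $g=\pi^{-n/4}e^{-x^2/2}$. The transform $\mathcal Bu(X)=(u,\mathcal T_Xg)$ is an isometry into $L^2(\mathbb R^{2n},(2\pi h)^{-n}dX)$. Lemma 3.2 (i) gives, for all $j$ and $0\le t\le T$,
$$|(U(t)\mathcal T_Xg,\mathcal T_{X'}g)|\le C_j\big(1+|X'-\Phi_tX|/\varepsilon\big)^{-j}(1+\alpha(t))^{-j}.\tag{3.4}$$
For $t=T$, this bounds the kernel of $A=\mathcal BU(T)\mathcal B^*$. The next lemma is a standard localization of the norm.

**Lemma 3.3.** *Suppose that the kernel of $\mathcal A$ is bounded by $C_*(1+|X'-\kappa X|/\varepsilon)^{-2n-2}$. For every $\eta>0$ there is $R_1$, depending only on $\eta,C_*,\kappa$, such that*
$$\|\mathcal A\|\le\eta+\sup_{X}\|1_{B(\kappa X,R_1\varepsilon)}\,\mathcal A\,1_{B(X,R_1\varepsilon)}\|.$$

*Proof.* The map $\kappa$ is bi-Lipschitz and preserves volume, so the kernel of $\mathcal A^*\mathcal A$ is $O((1+|X-X'|/\varepsilon)^{-2n-2})$. Average $1_B\mathcal A^*\mathcal A1_B$ over all translates $B$ of a ball of radius $R'\varepsilon$, dividing by $|B|$. This multiplies the kernel by $1+O(|X-X'|/R'\varepsilon)$. Schur's lemma gives
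$$\|\mathcal A\|^2\le\sup_B\|\mathcal A1_B\|^2+C/R'.$$
We fix $R'$ large. For $R_1\gg R'$, inserting the cutoff on the left costs little, again by Schur's lemma. We may then enlarge the ball on the right. $\square$

### 3.3. Construction of the weights

Fix $\phi\in C(K)$ and $\varpi>\varpi_0>\mathcal P^u(\phi)$. Take $T$ so large that, for $X\in K$,
$$\Lambda_X:=\min_{v\in E^u_X,\,|v|=1}|d\kappa(X)v|\ \ge\ 10\max\big(1,\|d\kappa|_{E_X^c}\|,\|d\kappa|_{E_X^s}\|\big).\tag{3.5}$$
For $X$ near $K$, choose a nearest point $\hat X\in K$, and decompose vectors according to the splitting at $\hat X$. For a parameter $R\ge1$, set
$$|v|_X=\max(|v^u|,R^{-1}|v^c|,|v^s|),\qquad \mathcal C(X)=\{v:|v|_X=|v^u|\}.$$
Let $C_0$ bound the three projections, so that $|v|_X\le C_0|v|$.

We cut $\mathbb R^{2n}$ into cubes of side $\delta$ and give them $4^n$ *colours*, according to the parities of their coordinates. Distinct cubes of one colour are at distance at least $\delta$. The *itinerary* of a sequence of points is the sequence of cubes containing them. We write $\phi_T(\square)$ for the supremum of $\phi_T$ over the points of $K$ within distance $\delta$ of the cube $\square$.

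In this paragraph, $\delta$ is small in terms of $T$ and $R$, and the other small parameters are small in terms of $\delta$. We denote by $o(1)$ quantities which these choices make as small as we wish.

**Lemma 3.4.** *For small $\delta$, there are $r_0,C>0$ with the following property. Consider any family of sequences $(X_0,\dots,X_{k-1})$ in $K_{r_0}$ with $|X_{j+1}-\kappa X_j|\le r_0$. Assume that they all have the same sequence of colours, and that $X_j-\tilde X_j\in\mathcal C(X_j)$ whenever two of them have the same itinerary up to time $j$. Then the sum over the distinct itineraries of the family satisfies*
$$\sum\exp\sum_{j<k}\phi_T(\square_j)\le Ce^{k(T\varpi_0+1)}.$$

*Proof.* Fix $\rho$ for which the expression defining $\mathcal P^u(\phi)$ is smaller than $\varpi_0$. After choosing $\delta$, fix an integer $m\ge1$ such that
$$\sum_{X\in\Sigma} e^{\phi_{mT}(X)}\le e^{mT\varpi_0}\tag{3.6}$$
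for all $(mT,\delta)$-separated sets $\Sigma$ of pairwise $\rho$-related points.

We claim that, if $r_0$ is small and $1/r_0\le j\le k-m$, the continuations $(\square_j,\dots,\square_{j+m-1})$ of any given $(\square_0,\dots,\square_{j-1})$ satisfy
$$\sum\exp\sum_{i=j}^{j+m-1}\phi_T(\square_i)\le e^{m(T\varpi_0+1)}.$$
Only finitely many cubes are involved, so the lemma follows by iteration.

If the claim fails, let $r_0\to0$, choose one sequence for each continuation, shift the time $j$ to $0$, and extract a subsequence. We obtain finitely many orbits $(Z_i)_{i<m}$ of $\kappa$ in $K$. Their points $Z_0$ are $(mT,\delta)$-separated, because distinct itineraries have the same colours.

For two of these orbits and $i<0$, the difference $D_i$ satisfies $|D_i|\le\sqrt{2n}\,\delta$ and $D_i\in\mathcal C(Z_i)$. Moreover $D_{i+1}=d\kappa(Z_i)D_i+O(|D_i|^2)$. By (3.5), $|D^u_{i+1}|\ge2|D^u_i|$, so $D_i\to0$ as $i\to-\infty$. The bounded ratios $\tau_i=(|D_i^c|+|D_i^s|)/|D_i^u|$ satisfy
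$$\tau_{i+1}\le\tfrac15\tau_i+O(|D_i|),$$
so they also tend to zero as $i\to-\infty$. For small $\delta$, the points $Z_0$ are therefore pairwise $\rho$-related. Since $\phi_T(\square_i)\le\phi_T(Z_i)+1$, the failure of the claim contradicts (3.6). $\square$

For $Y$ near $K$, let $B^u_Y$ be the closed unit ball of $E^u_{\hat Y}$. The *successors* of $Y$ are the points $\kappa Y+\varepsilon u$, where $u$ runs over a fixed maximal $20$-separated subset of $d\kappa(\hat Y)B^u_Y$. We denote their set by $\operatorname{Succ}(Y)$, and put $N=2n+1$.

**Proposition 3.5.** *If $T$ is large enough, then for every $R\ge1$ there are $r,C>0$ and, for small $h$, a function $w$ on $\mathbb R^{2n}$ with $1\le w\le Ch^{-d/2}$ and the following properties.*

*(a) $w(X+\varepsilon v)\le(1+C_0|v|)^Nw(X)$ for all $X,v$.*

*(b) $w(X+\varepsilon v)\le3^Nw(X)$ if $X_*\in K$, $|X-X_*|\le r$, $v\in E^c_{X_*}$ and $|v|\le R$.*

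*(c) $\displaystyle\sum_{X'\in\operatorname{Succ}(Y)}w(X')\le e^{T\varpi-\phi_T(\hat Y)}w(Y)$ for $Y\in K_r$.*

*Proof.* For $f\ge0$, define
$$\mathcal Mf(X)=\sup_{\substack{Y\in K_r\\|Y-X|\le h^{1/4}}}\big(1+|Y-X|_Y/\varepsilon\big)^{-N}e^{\phi_T(\hat Y)}\sum_{X'\in\operatorname{Succ}(Y)}f(X'),$$
with $\sup\emptyset=0$. This operator is monotone and sublinear. We first prove
$$\mathcal M^k1\le Ch^{-d/2}\big(C_ne^{T\varpi_0}\big)^k,\tag{3.7}$$
where $C_n$ depends only on $n$.

*Trees and labels.* The number $\mathcal M^k1(X_0)$ is a supremum over trees with root $X_0$. At each node $X_j$ of depth $j<k$, one chooses an allowed point $Y_j=X_j+\varepsilon e_j$, and the children of $X_j$ are the successors of $Y_j$. A node with no allowed point has no children. The value of a tree is the sum, over its branches of length $k$, of
$$\prod_{j<k}(1+|e_j|_{Y_j})^{-N}e^{\phi_T(\hat Y_j)}.$$

Fix a tree. For each cube $\square$ involved, choose $Z\in K$ within distance $\delta$ of it, and a linear map $L_\square$ with $|v|_Z\le|L_\square v|\le\sqrt3|v|_Z$. The *label* of $X_j\in\square$ consists of the colour of $\square$ and the integer part $l_j\in\mathbb Z^{2n}$ of $2nL_\square e_j$. Then $1+|l_j|$ is at most $1+|e_j|_{Y_j}$ times a dimensional constant. Two nodes in one cube with one label satisfy
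$$|e_j-\tilde e_j|_{X_j}\le2.\tag{3.8}$$
We fix a sequence of labels and consider only the branches which carry it.

*The cone property.* We claim that two such branches with the same itinerary before time $j$ either coincide up to time $j$, or satisfy
$$D_j:=(X_j-\tilde X_j)/\varepsilon\in\mathcal C(X_j),\qquad |D_j|_{X_j}\ge10.\tag{3.9}$$
This is clear for $j=0$. Suppose that it holds at time $j$, and that $X_j,\tilde X_j$ lie in one cube.

If the branches coincide up to time $j$ and then separate, $D_{j+1}$ lies in $E^u_{\kappa\hat Y_j}$ and has length at least $20$. This gives (3.9) at time $j+1$.

Otherwise (3.9) holds at time $j$. For some $v\in B^u_{Y_j}$ and $\tilde v\in B^u_{\tilde Y_j}$, we have
$$D_{j+1}=d\kappa(\hat X_j)\big(D_j+e_j-\tilde e_j+v-\tilde v\big)+o(1)|D_j|_{X_j}.$$
By (3.8), the vector added to $D_j$ has norm at most $5\le\frac12|D_j|_{X_j}$. By (3.5), the main term has an unstable component of norm at least $\frac12\Lambda_{\hat X_j}|D_j|_{X_j}$. Its other components have norm at most $\frac3{20}\Lambda_{\hat X_j}|D_j|_{X_j}$. So (3.9) holds at time $j+1$, and the claim is proved.

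*Counting.* The branches with a given itinerary $(\square_0,\dots,\square_{k-1})$ have their endpoints in a set of diameter $O(\delta)$. By (3.9), the projections of these endpoints on one nearby unstable space are $\varepsilon$-separated. There are therefore $O(h^{-d/2})$ such branches. Also by (3.9), Lemma 3.4 applies to the itineraries once $r$ and $h$ are small. The fixed sequence of labels thus contributes at most
$$Ch^{-d/2}e^{k(T\varpi_0+1)}\prod_{j<k}C_n'(1+|l_j|)^{-N}.$$
Since $N>2n$, summing over the labels gives (3.7).

*The weight.* Take $T$ so large that $C_ne^{T\varpi_0}\le\frac12e^{T\varpi}$, and set
$$w_0=\sum_{k\ge0}e^{-kT\varpi}\mathcal M^k1,\qquad w=\max\big(1,e^{-T\varpi}\mathcal Mw_0\big).$$
Sublinearity and (3.7) give $1\le w\le w_0\le Ch^{-d/2}$.

In the supremum defining $\mathcal Mw_0$, a point $Y\in K_r$ with $|Y-X|>h^{1/4}$ would contribute $O(h^{N/4-d/2})$, which tends to zero. For small $h$ we may therefore drop the condition $|Y-X|\le h^{1/4}$ without changing $w$. Now (a) follows from the triangle inequality for $|\cdot|_Y$ and from $|v|_Y\le C_0|v|$. For (b), only the points $Y$ within $h^{1/4}$ of $X+\varepsilon v$ matter, and for them $|v|_Y\le2$. Taking $X=Y$ and using $w\le w_0$ gives (c). $\square$

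### 3.4. The weighted estimate

**Choice of the potentials.** Let $\beta'<\beta$. In (2.1), replace $\gamma(\mu)$ by $-T_0^{-1}\int\log m_{T_0}\,d\mu$. The resulting functions of $\mu$ are lower semicontinuous and increase along $T_0=2^k$. By compactness, their minima tend to $\beta$. For some $T_0$, the continuous function
$$\phi=\frac2{T_0}\log m_{T_0}-2\operatorname{Re}c-\log J_1^u$$
therefore satisfies $\max_\mu\big(\mathcal H^u(\mu)+\mathcal H^s(\mu)+\int\phi\,d\mu\big)<-2\beta'$.

The functionals $\mathcal P^u,\mathcal P^s$ are convex, monotone and Lipschitz. They commute with the addition of constants, and they are unchanged by adding $f\circ\Phi_t-f$. Their Legendre transforms are thus finite only at invariant probability measures, where they equal $-\mathcal H^u$ and $-\mathcal H^s$. Fenchel's duality theorem gives
$$\inf_{\phi^u+\phi^s=\phi}\big(\mathcal P^u(\phi^u)+\mathcal P^s(\phi^s)\big)=\max_\mu\Big(\mathcal H^u(\mu)+\mathcal H^s(\mu)+\int\phi\,d\mu\Big).$$
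We can then fix $\phi^u+\phi^s=\phi$ and numbers $\varpi_u,\varpi_s$ with
$$\varpi_u>\mathcal P^u(\phi^u),\qquad \varpi_s>\mathcal P^s(\phi^s),\qquad \varpi_u+\varpi_s<-2\beta'.\tag{3.10}$$

Cut $[0,T]$ into intervals of length $T_0$ and average over the position of the first cut. Submultiplicativity gives
$$\log m_T(X)\le T_0^{-1}\int_0^T\log m_{T_0}(\Phi_tX)\,dt+O(1).$$
Similarly, $\log J^u_T(X)=\int_0^T\log J_1^u(\Phi_tX)\,dt+O(1)$. Hence, with $C$ independent of $T$ and of $X\in K$,
$$m_T(X)^2\,e^{-2\int_0^T\operatorname{Re}c(\Phi_tX)dt}\,J_T^u(X)^{-1}\le Ce^{\phi^u_T(X)+\phi^s_T(X)}.\tag{3.11}$$

**The conjugated operator.** Let $w_u$ be given by Proposition 3.5 for $(\phi^u,\varpi_u)$. Let $w_s$ be given by the same proposition for the reversed flow and $(\phi^s,\varpi_s)$. Set
$$W=(w_u/w_s)^{1/2},\qquad \Theta=e^{T(\varpi_u+\varpi_s)/2}.$$

**Proposition 3.6.** *There is $C_1$, independent of $T$, such that for every large $T$ one can choose $R$ and $r'>0$ for which, with $\chi=1_{K_{r'}}$ and $h$ small,*
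$$\|W\chi A\chi W^{-1}\|\le C_1\Theta .$$

*Proof.* By (a) and (c), for $X,X'\in K_r$,
$$\frac{w_u(X')}{w_u(X)}+\frac{w_s(X)}{w_s(X')}\le C_T\big(1+|X'-\kappa X|/\varepsilon\big)^N,\tag{3.12}$$
where $C_T$ does not depend on $R$. By (3.4), Lemma 3.3 applies with $\eta=\Theta$ and gives a radius $R_1$ independent of $R$. We now choose $R=\max(1,C_0R_1)$.

It suffices to prove the following, with $C$ independent of $T$. Whenever $h_k\to0$ and $X_k\to X\in K$, there is a subsequence along which
$$\limsup_k\big\|1_{B(\kappa X_k,R_1\varepsilon)}WAW^{-1}1_{B(X_k,R_1\varepsilon)}\big\|\le C\Theta.\tag{3.13}$$
Indeed, if no $r'$ and $h_0$ were suitable for $C_1=C+2$, Lemma 3.3 would produce a sequence contradicting (3.13). In the rest of the proof, constants denoted by $C$ are independent of $T$.

*The limiting operator.* Use the variables $X_k+\varepsilon Z$ and $\kappa X_k+\varepsilon Z'$. Up to unimodular multipliers, $A$ becomes $\mathcal B_1U_{X_k}(T)\mathcal B_1^*$, where $\mathcal B_1$ is $\mathcal B$ for $h=1$. By Lemma 3.2, after extraction its kernel converges locally uniformly to that of
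$$\theta e^{-\int_0^Tc(\Phi_tX)dt}\,\mathcal B_1\mathcal V[Q]\mathcal B_1^* .$$

Choose symplectic coordinates $Z=L(y,z)$ and $Z'=L'(y',z')$, with $y=(u,s)\in\mathbb R^d\times\mathbb R^d$, such that $u,s,z$ parametrize $E^u,E^s,E^c$ at $X$, and likewise at $\kappa X$. We may take $L,L'$ in a fixed compact subset of the symplectic group. In these coordinates
$$d\kappa(X)(u,s,z)=(\Gamma u,{}^t\Gamma^{-1}s,\Gamma_cz),$$
where $\|\Gamma^{-1}\|\le1$ for large $T$ and $|\det\Gamma|\ge J^u_T(X)/C$.

By condition (3), the quadratic part of the non-positive polynomial $\operatorname{Re}Q_t$ vanishes on $E^u\oplus E^s$ at $\Phi_tX$. Hence $\operatorname{Re}Q_t$ is invariant under translations in these directions, and $\operatorname{Re}Q_t\circ d\Phi_t(X)$ depends only on $z$. Now $\mathcal V[Q]$ is the product of a metaplectic operator quantizing $d\kappa(X)$ and of $\mathcal V[\operatorname{Re}Q_t\circ d\Phi_t(X)]$. After the metaplectic changes of coordinates, it therefore becomes
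$$\mathcal D\otimes\mathcal V_c,\qquad \mathcal Df(x)=|\det\Gamma|^{-1/2}f(\Gamma^{-1}x),\qquad \|\mathcal V_c\|\le m_T(X).$$
The last inequality is Lemma 3.1 (i) and (iii).

*The limiting weights.* On the two balls, (b) allows us to set $z=0$ and $z'=0$ in the weights, at the price of a factor $C$. By (a) and (3.12), we may assume that the functions
$$\frac{w_u(X_k+\varepsilon L(y,0))}{w_u(X_k)},\quad \frac{w_u(\kappa X_k+\varepsilon L'(y',0))}{w_u(X_k)},\quad \frac{w_s(X_k+\varepsilon L(y,0))}{w_s(\kappa X_k)},\quad \frac{w_s(\kappa X_k+\varepsilon L'(y',0))}{w_s(\kappa X_k)}$$
converge locally uniformly to $\omega_u,\omega_u',\omega_s,\omega_s'$. Each limit satisfies
$$\omega(y+y_1)\le(1+C|y_1|)^N\omega(y),\tag{3.14}$$
and $\omega_u,\omega_s'$ are positive. If $\omega_u'$ or $\omega_s$ vanishes somewhere, it vanishes identically, and the left side of (3.13) is zero. We assume that all four are positive.

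Fix $y=(u,s)$ and apply (c) at $Y_k=X_k+\varepsilon L(y,0)$. For large $k$, the balls of radius $21\varepsilon$ around the successors of $Y_k$ cover
$$\kappa X_k+\varepsilon\,d\kappa(X)\big(L(y,0)+B^u_X\big).$$
Using (a) on each ball, we obtain, for some $c_0>0$ independent of $T$,
$$|\det\Gamma|\int_{|u_1|\le c_0}\omega_u'\big(\Gamma(u+u_1),{}^t\Gamma^{-1}s\big)\,du_1\le C\,\Theta_u\,\omega_u(u,s),\qquad \Theta_u=e^{T\varpi_u-\phi_T^u(X)}.\tag{3.15}$$
For the reversed flow, the same argument gives
$$|\det\Gamma|\int_{|s_1|\le c_0}\omega_s\big(\Gamma^{-1}u',{}^t\Gamma(s'+s_1)\big)\,ds_1\le C\,\Theta_s\,\omega'_s(u',s'),\qquad \Theta_s=e^{T\varpi_s-\phi_T^s(X)}.\tag{3.16}$$

*Schur's lemma.* We now remove the cutoffs. It remains to bound the limiting operator from $L^2(\omega_u/\omega_s)$ to $L^2(\omega'_u/\omega'_s)$. The changes of coordinates have replaced $g$ by windows lying in a bounded subset of $\mathscr S$. Passing from one such window to another is a convolution-type operator with rapidly decreasing kernel, so by (3.14) it has norm at most $C$ on our weighted spaces. We may thus use the standard Gaussian in the new coordinates. The weights depend only on $y$ and $y'$, so the central factor contributes at most $m_T(X)$.

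Reducing $\Gamma$ to its singular values, a Gaussian integration shows that the wave packet kernel of $\mathcal D$ is bounded by $2^{d/2}|\det\Gamma|^{-1/2}\mathsf k(y',y)$, where
$$\mathsf k(y',y)=\exp\Big(-\tfrac14|\Gamma^{-1}u'-u|^2-\tfrac14|s'-{}^t\Gamma^{-1}s|^2\Big).$$
Let us integrate $\mathsf k\,\omega_u'$ in $y'$. The integration in $s'$ is handled by (3.14). We then write $u'=\Gamma(u+u_1)$, cover the space of $u_1$ by a lattice of balls of radius $c_0$, and apply (3.15) and (3.14) on each ball. Together with the symmetric argument based on (3.16), this gives
$$\int\mathsf k\,\omega_u'\,dy'\le C\Theta_u\,\omega_u(y),\qquad \int\mathsf k\,\omega_s\,dy\le C\Theta_s\,\omega_s'(y').$$
By the Cauchy–Schwarz inequality,
$$\int\Big(\int\mathsf k|f|\,dy\Big)^2\frac{\omega_u'}{\omega_s'}\,dy'\le C\Theta_s\iint\mathsf k\,\frac{|f|^2}{\omega_s}\,\omega_u'\,dy\,dy'\le C\Theta_s\Theta_u\int|f|^2\frac{\omega_u}{\omega_s}\,dy .$$
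The square of the left side of (3.13) is therefore at most
$$C\,m_T(X)^2e^{-2\int_0^T\operatorname{Re}c(\Phi_tX)dt}J^u_T(X)^{-1}\Theta_u\Theta_s .$$
By (3.11), this is at most $C\Theta^2$. $\square$

### 3.5. Exponential decay in time

By (3.10), we may fix $T$ so large that $(C_1+1)\Theta\le\frac12e^{-\beta'T}$. Let $A_0$ be obtained by restricting the kernel of $A$ to the pairs $(X',X)$ with
$$|X'-\kappa X|\le h^{1/4},\qquad \int_0^Ta(\Phi_tX)\,dt\le h^{1/2}.\tag{3.17}$$
By (3.4), $\|A-A_0\|=O(h^\infty)$ and $\|A_0\|=O(1)$. Since $\sup W/\inf W\le Ch^{-d/2}$, Proposition 3.6 gives, for small $h$,
$$\|W\chi A_0\chi W^{-1}\|\le\tfrac12e^{-\beta'T}.$$

There is an integer $l_0$ such that, for small $h$, every chain $X_{-l_0},\dots,X_{l_0}$ whose consecutive points satisfy (3.17) has $X_0\in K_{r'}$. Otherwise we could let $l_0\to\infty$ and $h\to0$. The points $X_0$ stay bounded, by the assumption on $a$ at infinity, and a limit point would have an undamped orbit without belonging to $K$. Consequently,
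$$A_0^k=A_0^{l_0}\,\chi(\chi A_0\chi)^{k-2l_0}A_0^{l_0},\qquad k\ge2l_0 .$$
It follows that, for all $k\ge0$,
$$\|A_0^k\|\le M_h\big(\tfrac12e^{-\beta'T}\big)^k,\qquad M_h=Ch^{-d/2}.$$
Expanding $(A_0+(A-A_0))^k$, we obtain for small $h$
$$\|A^k\|\le M_h\big(\tfrac12e^{-\beta'T}+M_h\|A-A_0\|\big)^k\le M_he^{-\beta'kT}.$$
Finally, $U(kT)=\mathcal B^*A^k\mathcal B$, and $U(t)$ is uniformly bounded for $0\le t\le T$. This proves Theorem 2.1. $\square$

## 4. Proofs of the other statements

### 4.1. Proof of Theorem 2.2

Theorem 2.1 with $d=0$ gives the estimate for every $\beta'<\beta_0$. Conversely, suppose that $\|U(t)\|\le Ce^{-\beta't}$ uniformly for small $h$. Lemma 3.2 (ii) with $X_k=X\in K$ and Lemma 3.1 (i) give
$$m_T(X)\,e^{-\int_0^T\operatorname{Re}c(\Phi_tX)dt}\le Ce^{-\beta'T}.$$
We take logarithms, integrate against $\mu$ and let $T\to\infty$. This gives $\beta'\le\beta_0$.

Let $c=0$. If some $S(X)$ is coisotropic, so is every subspace containing it. Then $m_T(X)=1$ for all $T$ by Lemma 3.1 (ii), and the last inequality excludes $\beta'>0$.

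Conversely, if $\beta_0=0$, then $\max_Km_T=1$ for every $T$. Choose $X_j\in K$ with $m_{2j}(\Phi_{-j}X_j)=1$, and let $X$ be a limit point. Submultiplicativity and continuity give $m_{2T}(\Phi_{-T}X)=1$ for all $T$. By Lemma 3.1 (ii), the spaces defined like $S(X)$ but with $|t|\le T$ are coisotropic. They decrease with $T$, so they equal $S(X)$ for large $T$. $\square$

### 4.2. Proof of Corollary 2.3

Let $H=-h^2\Delta+V$. Suppose that there are resonances $z=z(h)$ along a sequence $h\to0$, with $\operatorname{Re}z\to E\in I'$ and $\operatorname{Im}z\ge-\beta'h$. We use the following standard facts about resonant states $u$, normalized in $L^2$ of a large ball; see [BM], [NZ1, Theorem 4] and [DZ, Chapter 6]. Over the interior of the ball, the semiclassical wave front set of $u$ consists of points of energy $E$ with bounded backward orbit, and it meets $K(\{E\})$.

Let $R_0$ be such that $\operatorname{supp}V\subset\{|x|<R_0\}$, and let
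$$\mathcal Z=\{|x|\le R_0,\ \xi^2+V(x)\in I\}.$$
Take $c=0$ and $b=\xi^2+V$ near $\mathcal Z$. Let $a$ be the square of a smooth non-negative function which vanishes exactly on $\mathcal Z$ and equals $1$ near infinity. Then $K=K(I)$, the splitting is admissible, and $\beta>\beta'$.

Let $\zeta$ be a smooth cutoff supported in the interior of $\mathcal Z$ and equal to $1$ near $K(\{E\})$. After cutting $u$ off outside a larger ball, set $v=\zeta^wu$. Then
$$f:=(P+iz)v=-i[H,\zeta^w]u+O(h^\infty).$$
Thus $f$ is microlocalized in a compact set, disjoint from $K$, whose points have bounded backward orbits. Their forward orbits all leave $\mathcal Z$ before some time $t_0$, so $U(t_0)f=O(h^\infty)$ by (3.4). Theorem 2.1, applied with a rate between $\beta'$ and $\beta$, gives
$$v=-\frac1h\int_0^\infty e^{itz/h}U(t)f\,dt=-\frac1h\int_0^{t_0}e^{itz/h}U(t)f\,dt+O(h^\infty).$$
By (3.4) and the invariance of $K$, the right side has no wave front set on $K$. This is a contradiction. $\square$

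### 4.3. Proof of Proposition 2.4

By compactness, the new undamped set $\tilde K$ lies in any given neighbourhood of $K$ when $\tilde b$ is close to $b$. Partially hyperbolic splittings persist under $C^1$ perturbations of the flow [HPS]. So $\tilde K$ carries invariant bundles $\tilde E^u,\tilde E^s$ close to $E^u,E^s$. The symplectic orthogonal of their sum is invariant and close to $E^c$, and the resulting splitting is admissible. For both flows, $m_t=1$.

Choose $\phi^u,\phi^s$ as in (3.10), and extend them continuously near $K$. On $\tilde K$, their sum is close to $-2\operatorname{Re}c-\log\tilde J_1^u$. It is therefore enough to show $\tilde{\mathcal P}^u(\phi^u)\le\varpi_u$, the stable case being symmetric.

Fix $\mathcal P^u(\phi^u)<\varpi_0<\varpi_u$, take $T$ large and $R=1$, and let $\delta,r_0$ be given by Lemma 3.4. For $\tilde b$ close to $b$, the orbits of $\tilde\kappa=\tilde\Phi_T$ in $\tilde K$ are sequences of the kind considered in that lemma. By (3.5), if the difference of two points of $\tilde K$ lies in $\mathcal C$ and has length at most $\sqrt{2n}\,\delta$, then its image under $\tilde\kappa$ lies in $\mathcal C$ and has at least twice the norm.

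Let $\Sigma\subset\tilde K$ be a $(kT,\delta')$-separated set of pairwise $\delta$-related points. Their differences lie in $\mathcal C$ in the distant past. They therefore lie in $\mathcal C$ at time $0$, and remain there as long as the itineraries agree. So Lemma 3.4 applies to each of the $4^{nk}$ sequences of colours.

Points of $\Sigma$ with one itinerary are $\delta'/C$-separated at time $k-1$, because their differences expand. Their number is thus bounded independently of $k$. Moreover $\int_0^T\phi^u(\tilde\Phi_tX)\,dt\le\phi^u_T(\square)+1$ for $X\in\tilde K\cap\square$. We conclude that
$$\tilde{\mathcal P}^u(\phi^u)\le\varpi_0+\frac{2+n\log4}{T}\le\varpi_u$$
if $T$ was chosen large enough. $\square$
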